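\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}{(-\Delta)^s}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Relaxation and internal modes of fractional Allen--Cahn layers in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hamiltonian dynamics near one-dimensional fractional Allen--Cahn layers. Our main result concerns the Peierls--Nabarro layer $K=2\arctan x$ and the equation $u_{tt}+(-\Delta)^{1/2}u=\sin u$. We prove that every solution starting close to $K$ in the energy space relaxes, locally in space and in time average, to the set of stationary states. No symmetry, decay or additional regularity is assumed. Odd solutions relax to $K$ itself. In particular there are no small wobbling kinks, whereas the local sine-Gordon equation has them. The proof classifies the invariant probability measures near the layer by means of an exact virial identity and an explicit Fermi golden rule. For the cubic equation we find a spectral transition in the order $s$: the layer has infinitely many odd internal modes if $s<s_*$ and finitely many if $s>s_*$, where $s_*\approx0.95$ is the root of an explicit equation.
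\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The fractional Allen--Cahn equation
\[
\fl u+W'(u)=0\qquad\text{on }\R,\quad s\in(0,1),
\]
with a double-well potential $W$, has an increasing solution joining the two wells. This solution, the \emph{layer}, is unique up to translations \cite{CSM,CS}. Two potentials have received most of the attention. The first is $W=\frac14(1-u^2)^2$, whose odd layer we denote by $\Phi_s$. Carballeira, Galant and G\'omez-Serrano \cite{CGG} recently determined the behavior of the energy of $\Phi_s$ as a function of $s\in(1/2,1]$. Their proof rests on the coercivity of the linearized operator on odd functions. The second is the Peierls--Nabarro potential $W=1+\cos u$ at the critical order $s=1/2$. Its layer is
\[
K(x)=2\arctan x,
\]
see \cite{Toland}. Up to normalization, this is also the profile that produces the pole of the energy at $s=1/2$ in \cite{CGG}.

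Minimality and coercivity show that a layer is orbitally stable for the wave equation $u_{tt}+\fl u+W'(u)=0$. They do not show whether a perturbation eventually leaves the layer or oscillates around it forever. For $s=1$ this question has a large literature. Kowalczyk, Martel and Mu\~noz \cite{KMM} proved that the $\phi^4$ kink is asymptotically stable under odd perturbations in the energy space, and other potentials are treated in \cite{KM,KMMV}. For the sine-Gordon kink the corresponding statement is false, because there are time-periodic \emph{wobbling kinks} arbitrarily close to it \cite{Segur,AMP}. It becomes true in weighted spaces \cite{LSch,CL}. For $s<1$, Stefanov and Kevrekidis \cite{SK} proved asymptotic stability for the parabolic flow and spectral stability for the wave flow. We know of no result on the relaxation of a fractional layer under the nonlinear wave flow.

We prove such a result for
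\begin{equation}\label{eq:main}
u_{tt}+\Lambda u=\sin u\qquad\text{on }\R\times\R,\qquad \Lambda:=(-\Delta)^{1/2}.
\end{equation}
This is the nonlocal sine-Gordon equation of Josephson electrodynamics, where $K$ describes an Abrikosov--Josephson vortex \cite{Gurevich}. We also show that the cubic equation has a very different linear structure.

\subsection{Main results}
Let $X=H^{1/2}(\R)\times L^2(\R)$ be the energy space. Put $K_y=K(\cdot-y)$ for $y\in\R$ and $K_{\pm\infty}=\mp\pi$. With the weight $\omega(x)=(1+x^2)^{-1}$, we measure the local distance to these stationary states by
\[
D(u,u_t):=\min_{y\in[-\infty,+\infty]}\|\omega(u-K_y)\|_{L^2}+\|\omega u_t\|_{H^{-1/2}}.
\]

\begin{theorem}[Relaxation]\label{thm:main}
There is $\delta>0$ with the following property. For every $\eta>0$ there is $T_\eta$ such that every solution of \eqref{eq:main} with
\begin{equation}\label{eq:small}
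\|(u(0)-K,u_t(0))\|_X\le\delta
\end{equation}
satisfies
\[
\frac1T\int_{t_0}^{t_0+T}D(u(t),u_t(t))\,dt\le\eta
\qquad\text{for all }t_0\in\R\text{ and }T\ge T_\eta .
\]
If the initial data are odd, the same holds with $y=0$ in place of the minimum over $y$.
\end{theorem}

Thus, outside a set of times of density zero, an observer in a fixed bounded window sees a layer at rest, or a pure phase if the layer has moved away. The waiting time $T_\eta$ does not depend on the solution.

\begin{corollary}[No wobbling kinks]\label{cor:wobble}
Let $u$ be a solution satisfying \eqref{eq:small} such that $\{(u(t)-K,u_t(t)):t\ge0\}$ is relatively compact in $X$. Then $u\equiv K_y$ for some $y\in\R$. This applies in particular to periodic and almost periodic solutions.
\end{corollary}

Both statements fail for the same potential at $s=1$, even for odd data, because of the wobbling kinks.

Our second theorem concerns the operator $\mathcal L_s=\fl+3\Phi_s^2-1$ on odd functions. Its essential spectrum is $[2,\infty)$, and its eigenvalues below $2$ are the odd \emph{internal modes} of the cubic layer. For $s=1$ there is exactly one. Set
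\begin{equation}\label{eq:R}
R(s):=\frac{3\,\Gamma(s+\frac12)\,\Gamma(\frac34-\frac s2)^2}{\sqrt\pi\,\Gamma(1-s)\,\Gamma(\frac34+\frac s2)^2}.
\end{equation}

\begin{theorem}[Internal modes of the cubic layer]\label{thm:cubic}
The equation $R(s)=1$ has a unique root $s_*$ in $(0,1)$, and $s_*>1/2$. The layer $\Phi_s$ has infinitely many odd internal modes if $0<s<s_*$, and finitely many if $s_*<s<1$.
\end{theorem}

Numerically $s_*\approx0.95$. The mechanism is the one known for Schr\"odinger operators with inverse-square tails \cite{KS}. It is absent for the Peierls--Nabarro potential, whose third derivative vanishes at the wells.

These results have limits. Theorem~\ref{thm:main} gives convergence in time average, and we do not prove convergence as $t\to\infty$. For data that are not odd, we do not decide whether the layer stays in a bounded region. The nonlinear problem for the cubic equation remains open. Theorem~\ref{thm:cubic} shows that for $s<s_*$ it involves infinitely many discrete modes.

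\subsection{Preliminaries}\label{ss:prelim}
We write $\ip\cdot\cdot$ for the $L^2$ pairing, $\|\cdot\|_r$ for the $L^r(\R)$ norm, and $\|f\|_{H^{1/2}}^2=\ip{(\Lambda+1)f}f$. Constants in $\lesssim$ and $O(\cdot)$ are absolute, except for a dependence on fixed exponents and test functions. We use the formula
\begin{equation}\label{eq:douglas}
\ip{\Lambda f}g=\frac1{2\pi}\iint\frac{(f(x)-f(x'))(g(x)-g(x'))}{(x-x')^2}\,dx\,dx'
\end{equation}
and the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
\|f\|_r\lesssim\|f\|_2^{2/r}\|\Lambda^{1/2}f\|_2^{1-2/r},\qquad 2\le r<\infty .
\end{equation}

Let $H$ be the Hilbert transform, with symbol $-i\sgn\xi$, so that $\Lambda=H\partial_x$. It is antisymmetric, and bounded on $L^r$ for $1<r<\infty$. The map $p\mapsto p+iHp$ identifies the real space $L^2$ with the Hardy space $\mathcal H^2$ of the upper half-plane, multiplying norms by $\sqrt2$.

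Put $\varphi(x)=x/(1+x^2)$. Then
\begin{equation}\label{eq:algebra}
\begin{gathered}
K'=2\omega,\qquad xK'=\sin K=2\varphi,\qquad \cos K=2\omega-1,\qquad H\omega=\varphi,\qquad H\varphi=-\omega,\\
\omega'=-2\varphi\omega,\qquad \varphi'=2\omega^2-\omega,\qquad\varphi^2=\omega-\omega^2,\qquad \|\varphi\|_2^2=\|\omega\|_2^2=\pi/2 .
\end{gathered}
\end{equation}
In particular $\Lambda K=\sin K$. Let $\cR$ be the algebra of real rational functions that vanish at infinity and have poles only at $\pm i$. It is preserved by $\partial_x$, $x\partial_x$ and $H$, and it is contained in $W^{k,r}$ for all $k$ and all $r>1$.

For $u=K+v$, the force in \eqref{eq:main} is
\[
-\Lambda u+\sin u=-\Lambda v+F(v)=-Lv+N(v),
\]
where
\[
L=\Lambda+1-2\omega,\qquad F(v)=\sin(K+v)-\sin K,\qquad N(v)=F(v)-v\cos K .
\]
We set $G(x,v)=\int_0^vF(x,\tau)\,d\tau$ and note that $\partial_xG=K'N$. Since $F$ is globally Lipschitz on $L^2$, the Cauchy problem is globally well posed for $(u-K,u_t)\in C(\R;X)$. The renormalized energy
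\begin{equation}\label{eq:energy}
\tfrac12\|u_t\|_2^2+\tfrac12\ip{\Lambda v}v-\int G(v)\,dx=\tfrac12\|u_t\|_2^2+\tfrac12\ip{Lv}v+O(\|v\|_3^3)
\end{equation}
is conserved. The translates $K_y$ form a curve of critical points, so they all have energy zero. Hence \eqref{eq:energy} has the same value if it is computed relative to $K_y$ instead of $K$.

\subsection{Strategy of the proof}
For $s=1$, the method of \cite{KMM,KM} combines virial functionals, such as $\int\Psi(x)u_xu_t$, with the Fermi golden rule of Sigal \cite{Sigal} and Soffer--Weinstein \cite{SW}. We use both ideas, but three difficulties arise. First, the momentum density $u_xu_t$ is not controlled by the energy when $s<1$, so the virial functional is not defined on $X$. Second, $\Lambda$ is incompatible with exponential weights. Third, $L$ has both an eigenfunction $\varphi$ and a resonance $\cos K$ at the bottom of its continuous spectrum.

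We deal with the first two by passing to invariant measures. Under an invariant measure, the time derivative of a regularized virial functional has mean zero, however large the functional is. This derivative is controlled by the energy, so the regularization and the spatial cutoff can both be removed. The result is an exact identity. It is an averaged version of the identities used to exclude breathers in \cite{KMM2}. The reduction of local attraction to a rigidity theorem for limiting trajectories is in the spirit of \cite{KK}.

For the third difficulty we conjugate $L$ to $\Lambda+1$ by a Blaschke factor. This gives an explicit operator $\cD$ whose commutator with $L$ is $L-1$ on the orthogonal complement of $K'$. The resulting virial identity bounds the radiation and the speed of the layer by the square of the amplitude of $\varphi$. The Fermi golden rule, whose coefficient equals $-\pi/(4e^3)$, then forces this amplitude to vanish.

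\medskip\noindent\textbf{Organization of the paper.} Section~\ref{sec:lin} treats the operator $L$. Section~\ref{sec:inv} reduces Theorem~\ref{thm:main} to a rigidity theorem for invariant measures. Sections~\ref{sec:virial} and~\ref{sec:FGR} prove that theorem. Section~\ref{sec:cubic} proves Theorem~\ref{thm:cubic} and is independent of the others.

\section{The linearized operator}\label{sec:lin}

The operator $L-1$ also arises for half-wave maps, and its spectrum was studied by Lenzmann and Schikorra \cite{LS}. We give a direct derivation of the facts we need. Let
\[
\beta=e^{iK}=\frac{i-x}{i+x},\qquad Up:=\re\bigl(\beta(p+iHp)\bigr)=p\cos K-(Hp)\sin K .
\]
Define the antisymmetric operators
\[
\cA=x\partial_x+\tfrac12,\qquad T=\varphi H+H\varphi,\qquad \cD=\cA+T .
\]
Let $\mathcal S_0$ be the set of real functions whose Fourier transform lies in $C_c^\infty(\R\setminus\{0\})$.

\begin{lemma}\label{lem:linear}
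The following hold.
\begin{enumerate}
\item[(i)] $L\omega=0$, $L\varphi=\varphi$, $\cD\varphi=0$ and $TK'=\omega-2\varphi'$.
\item[(ii)] $U$ is an isometry of $L^2$ onto $\{\varphi,\omega\}^\perp$, and it conjugates $\Lambda+1$ to the restriction of $L$ to this subspace.
\item[(iii)] If $p\in\mathcal S_0$ and $w=Up$, then $\cD w=\cA w+2\varphi Hw=U\cA p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:algebra}, $\Lambda\omega=\varphi'$ and $\Lambda\varphi=2\varphi\omega$, which gives the first two identities. Since $\varphi^2=(\omega-\varphi')/2$, we have $H(\varphi^2)=\varphi/2-\varphi\omega$. Hence $T\varphi=\varphi/2-2\varphi\omega=-\cA\varphi$. Finally, $TK'=2\varphi^2-H\omega'=2\varphi^2-\varphi'=\omega-2\varphi'$.

(ii) Write $P=p+iHp$ and $w=Up$, so that $w+iHw=\beta P$. Multiplication by $\beta$ maps $\mathcal H^2$ isometrically onto the functions that vanish at $i$. By Cauchy's formula, the value of $w+iHw$ at $i$ is $(\pi i)^{-1}(\ip w\varphi+i\ip w\omega)$. This identifies the range of $U$. Both $U$ and its adjoint $U^*h=h\cos K+H(h\sin K)$ preserve $H^1$. For $p\in H^1$,
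\[
\Lambda w=\re\bigl(-i(\beta P)'\bigr)=\re\bigl(\beta(-iP')\bigr)+K'w=U\Lambda p+2\omega w ,
\]
which is $LU=U(\Lambda+1)$.

(iii) Since $\beta P$ vanishes at $i$, the function $\varphi\beta P$ lies in $\mathcal H^2$. Thus $H(\varphi w)=\varphi Hw$ and $Tw=2\varphi Hw$. As $\cA$ commutes with $H$,
\[
\cA w=\re(\beta\cA P)+\re(ixK'\beta P)=U\cA p-2\varphi Hw.\qedhere
\]
\end{proof}

By (ii), every $v\in H^{1/2}$ with $v\perp\omega$ has a decomposition
\begin{equation}\label{eq:dec}
v=a\varphi+w,\qquad w=Up,\qquad a=\tfrac2\pi\ip v\varphi,\qquad
\sigma^2:=\|\Lambda^{1/2}p\|_2^2=\ip{(L-1)v}v .
\end{equation}
We call $v$ \emph{regular} if $p\in\mathcal S_0$. In that case $w$ is a Schwartz function. Regular functions are dense in $H^{1/2}\cap\omega^\perp$. On this space $\ip{Lv}v\ge\|v\|_2^2$, and always $\ip{Lv}v\ge\|v\|_{H^{1/2}}^2-2\|v\|_2^2$. Therefore
\begin{equation}\label{eq:coercive}
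\ip{Lv}v\ge\tfrac13\|v\|_{H^{1/2}}^2\qquad(v\perp\omega).
\end{equation}

\section{Orbital stability and invariant measures}\label{sec:inv}

Fix a small $\eps>0$. By the implicit function theorem, if $u$ is $L^2$-close to a translate of $K$, there is a unique $y$ such that $u-K_y$ is small and orthogonal to $K_y'$. For a solution we write
\[
v(t,x)=u(t,x+y(t))-K(x),\qquad q(t,x)=u_t(t,x+y(t)),\qquad c=\dot y,\qquad v\perp\omega .
\]
Since $u-K\in C^1(\R;L^2)$, the function $y$ is $C^1$. Denoting $x$-derivatives by primes, we have
\begin{equation}\label{eq:system}
v_t=q+c(K'+v'),\qquad q_t=-Lv+N(v)+cq',\qquad \ip q{K'}=-c\,(2\pi-\ip v{K''}).
\end{equation}
The last relation follows by differentiating $\ip v{K'}=0$. Conservation of \eqref{eq:energy}, together with \eqref{eq:coercive} and a continuity argument, gives the following. If $\delta$ is small, a solution satisfying \eqref{eq:small} has this decomposition for all $t\in\R$, and $\|(v,q)\|_X\lesssim\delta$.

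Let $\X^0$ be the set of global solutions that have the decomposition with $\|(v,q)\|_X\le\eps$ for all $t\in\R$. For them $|c|\lesssim\eps$. Let $\X^\pm$ be the set of global solutions $u=\pm\pi+v$ with $(v,v_t)\in C(\R;X)$ and $\|(v,v_t)\|_X\le\eps$ for all $t$. We give
\[
\X=\X^0\cup\X^+\cup\X^-
\]
the metrizable topology of locally uniform convergence in $t$ with values in $L^2_{\rm loc}$. Time translations act continuously on $\X$ and preserve each of the three disjoint parts.

\begin{lemma}\label{lem:compact}
The space $\X$ is compact, the sets $\X^\pm$ are closed, and $u\mapsto D(u(0),u_t(0))$ is continuous on $\X$.
\end{lemma}

\begin{proof}
Let $u_n\in\X$. Uniformly in $t$, the functions $u_n$, $\partial_tu_n$ and $\partial_t^2u_n$ are bounded in $H^{1/2}_{\rm loc}$, $L^2$ and $H^{-1/2}$ respectively. Along a subsequence, $u_n\to u$ in the topology above, and $\partial_tu_n(t)\rightharpoonup\partial_tu(t)$ in $L^2$ for every $t$.

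We may assume that all $u_n$ belong to the same part of $\X$. On $\X^\pm$ put $y_n\equiv\mp\infty$. On $\X^0$ the functions $y_n$ are uniformly Lipschitz. After a further extraction they converge locally uniformly to a limit $y$, which is either finite or identically $\pm\infty$. In all cases $u_n(t)-K_{y_n(t)}\rightharpoonup u(t)-K_{y(t)}$ in $H^{1/2}$. The bound by $\eps$ passes to the limit, and so does the orthogonality condition when $y$ is finite. The same is true of the equation, written as
\[
\partial_t^2u_n=-\Lambda(u_n-K_{y_n})+\sin u_n-\sin K_{y_n}.
\]
Uniqueness for the linear equation shows that the limit is continuous in time in the energy norm. Hence $u\in\X$, and $u\in\X^\pm$ if all $u_n$ are.

The continuity of $D$ follows from the decay of $\omega$, and from the compactness of multiplication by $\omega$ from $L^2$ to $H^{-1/2}$.
\end{proof}

\begin{theorem}[Rigidity]\label{thm:rigid}
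Let $\eps$ be small enough, and let $\mu$ be a Borel probability measure on $\X$ that is invariant under time translations. Then $\mu$-almost every $u$ is one of the stationary solutions $K_y$, $y\in[-\infty,+\infty]$.
\end{theorem}

We first deduce the main results from this theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\delta$ so that all solutions satisfying \eqref{eq:small} belong to $\X^0$. If the conclusion fails, there are $\eta>0$, solutions $u_n\in\X$, times $t_n$ and lengths $T_n\to\infty$ for which the average of $D$ over $[t_n,t_n+T_n]$ exceeds $\eta$. Let $\mu_n$ be the law of $u_n(t+\cdot)$, with $t$ uniformly distributed in this interval. By Lemma~\ref{lem:compact}, a subsequence converges weakly to a probability measure $\mu$ with $\int D\,d\mu\ge\eta$. Since $T_n\to\infty$, this measure is invariant. This contradicts Theorem~\ref{thm:rigid}.

Odd solutions form a closed invariant subset of $\X$, and the only odd $K_y$ is $K$. The same argument on this subset proves the last assertion.
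\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wobble}]
Choose $t_n\ge0$ with $D(u(t_n),u_t(t_n))\to0$. A subsequence of $(u(t_n)-K,u_t(t_n))$ converges in $X$, and the limit must be $(K_y-K,0)$ with $y$ finite. The conserved energy is therefore zero. By \eqref{eq:coercive}, $v=q=0$ for all times.
\end{proof}

\section{The virial identity}\label{sec:virial}

To prove Theorem~\ref{thm:rigid}, we may assume that $\mu$ is carried by one of the three parts of $\X$. We write $\E$ for the integral against $\mu$, all quantities being evaluated at $t=0$. The proof of Lemma~\ref{lem:compact} shows that $y$, $v$ and $q$ are Borel functions on each part. Suppose that $I$ is a bounded Borel function that is $C^1$ along trajectories, with bounded derivative $\dot I$. Then invariance gives
\begin{equation}\label{eq:stat}
\E\dot I=0 .
\end{equation}

\subsection{The Pohozaev identity in the mean}

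\begin{lemma}\label{lem:poho}
If $\mu$ is carried by $\X^0$, then
\begin{equation}\label{eq:poho}
\E\Bigl[\tfrac12\|q\|_2^2+\int G(v)\,dx+2\ip\varphi v\Bigr]=0 .
\end{equation}
If $\mu$ is carried by $\X^\pm$, then $\E\bigl[\frac12\|v_t\|_2^2-\int(1-\cos v)\,dx\bigr]=0$.
\end{lemma}

\begin{proof}
We begin with $\X^0$. Fix $\chi\in C_c^\infty(\R)$ with $\chi(x)=x$ near $0$. Let $A\ge1$, and let $m$ be a smooth even mollifier. Consider, in the original coordinates,
\[
I=\int A\chi(x/A)\,(m*u_x)(m*u_t)\,dx .
\]
Both $I$ and $\dot I$ are bounded on $\X^0$. With $\Psi(x)=A\chi((x+y)/A)$ we have
\begin{equation}\label{eq:Idot}
\dot I=-\tfrac12\int\Psi'(m*q)^2\,dx+\bigl\langle\Psi\,m*(K'+v'),\,m*(-\Lambda v+F(v))\bigr\rangle .
\end{equation}

\emph{Step 1: removing the mollifier.} An integration by parts in \eqref{eq:douglas} shows that $\ip{\Psi f'}{\Lambda f}=b_\Psi(f)$ for $f\in H^1$, where
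\[
b_\Psi(f):=-\frac1{4\pi}\iint\frac{(f(x)-f(x'))^2}{(x-x')^2}
\Bigl[\Psi'(x)+\Psi'(x')-2\,\frac{\Psi(x)-\Psi(x')}{x-x'}\Bigr]dx\,dx' .
\]
This quadratic form is continuous on $H^{1/2}$, with norm $O(\|\Psi'\|_\infty)$.

Next, \eqref{eq:douglas} and the estimate
\[
|F(x,\tau)-F(x',\tau')|\lesssim|\tau-\tau'|+|\tau'||K(x)-K(x')|
\]
give $\|F(v)\|_{H^{1/2}}\lesssim\|v\|_{H^{1/2}}$. Thus $\Psi v'\in H^{-1/2}$ can be paired with $F(v)$, and
\[
\ip{\Psi v'}{F(v)}=-\int\bigl(\Psi'G(v)+\Psi K'N(v)\bigr)\,dx .
\]
For smooth $v$ this is the chain rule. The general case follows by approximation, because $v_n\to v$ in $H^{1/2}$ implies $F(v_n)\rightharpoonup F(v)$ in $H^{1/2}$.

Let $m$ tend to the Dirac mass. For fixed $A$, all terms of \eqref{eq:Idot} converge and stay uniformly bounded. The terms containing $\Psi K'N(v)$ cancel, and \eqref{eq:stat} yields
\begin{equation}\label{eq:localpoho}
\E\Bigl[\tfrac12\int\Psi'q^2\,dx+b_\Psi(v)+\int\Psi'G(v)\,dx+\ip{\Psi K'}{Lv}\Bigr]=0 .
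\end{equation}

\emph{Step 2: removing the cutoff.} Since $LK'=0$, we may replace $\Psi$ by $\widetilde\Psi=\Psi-\Psi(0)$ in \eqref{eq:localpoho}. We have $|\widetilde\Psi'|\lesssim1$ and $|\widetilde\Psi(x)|\lesssim|x|$, uniformly in $A$ and $y$. For fixed $y$ and large $A$, we have $\widetilde\Psi(x)=x$ on any given bounded interval. Hence, as $A\to\infty$, $b_\Psi(v)\to0$ and $\widetilde\Psi K'\to2\varphi$ in $H^1$, with uniform bounds. Dominated convergence and $L\varphi=\varphi$ give \eqref{eq:poho}.

On $\X^\pm$ the same proof applies with $K$ replaced by $\pm\pi$ and $y$ by $0$. In that case $G(v)=\cos v-1$.
\end{proof}

This settles Theorem~\ref{thm:rigid} on $\X^\pm$. There $v_{tt}+\Lambda v+\sin v=0$. Applying \eqref{eq:stat} to $\ip v{v_t}$ and using Lemma~\ref{lem:poho} and \eqref{eq:GN}, we find
\[
\E\ip{\Lambda v}v=\E\int(2-2\cos v-v\sin v)\,dx\lesssim\E\|v\|_4^4\lesssim\eps^2\,\E\ip{\Lambda v}v .
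\]
Thus $v=0$ almost surely at $t=0$. By invariance and continuity, $v=0$ at all times.

From now on $\mu$ is carried by $\X^0$.

\subsection{The identity for the conjugate operator}
Let $S=\varphi'H+H\varphi'$. Define the continuous functional
\[
B(v):=-\int G(v)\,dx-2\ip\varphi{N(v)}+\ip{\tfrac12v+Tv}{-Lv+N(v)},\qquad v\in H^{1/2}.
\]
If $v$ is regular, then $\ip{xv'}{\Lambda v}=0$ by scale invariance, and $\ip{xv'}{F(v)}=-\int G(v)-2\ip\varphi{N(v)}$. Hence
\begin{equation}\label{eq:Breg}
B(v)=\ip{\cD v}{-Lv+N(v)}\qquad\text{for regular }v .
\end{equation}

\begin{proposition}\label{prop:virial}
We have
\begin{equation}\label{eq:virial}
\E\bigl[c^2(2\pi-\ip v{K''})-B(v)+c\ip{Sv}q\bigr]=0 .
\end{equation}
\end{proposition}

\begin{proof}
The following derivatives are obtained from \eqref{eq:system}:
\begin{align*}
\tfrac{d}{dt}\ip vq&=\|q\|_2^2+c\ip{K'}q+\ip v{-Lv+N},\\
\tfrac{d}{dt}\ip{Tv}q&=c\ip{TK'}q-c\ip{Sv}q+\ip{Tv}{-Lv+N},\\
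\tfrac{d}{dt}\ip\varphi q&=-\ip\varphi v+\ip\varphi N-c\ip{\varphi'}q .
\end{align*}
To justify them in the energy space, write the pairings in the original coordinates. There $u-K_y\in C(H^{1/2})\cap C^1(L^2)$ and $u_t\in C(L^2)\cap C^1(H^{-1/2})$. The translate of $T$ by $y$ has as time derivative the translate of $-cS$, and the term $\ip{Tq}q$ vanishes by antisymmetry.

By \eqref{eq:stat}, each right-hand side has mean zero. Combine them with the coefficients $\frac12$, $1$ and $-2$, and subtract \eqref{eq:poho}. The terms $\|q\|_2^2$ and $\ip\varphi v$ cancel, leaving
\[
\E\bigl[c\ip{\tfrac12K'+TK'+2\varphi'}q-c\ip{Sv}q+B(v)\bigr]=0 .
\]
By Lemma~\ref{lem:linear}(i), $\frac12K'+TK'+2\varphi'=K'$. The last relation in \eqref{eq:system} now gives \eqref{eq:virial}.
\end{proof}

\section{The internal mode: Fermi golden rule and rigidity}\label{sec:FGR}

We use the decomposition \eqref{eq:dec} and set $P=p+iHp$. For $h\in\cR$ let $\zeta_h=\ip vh+i\ip qh$. Define
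\[
z=\tfrac2\pi\zeta_\varphi,\qquad \rho=\sigma+|c|+|z|^2,\qquad M=(\E\rho^2)^{1/2},\qquad Z=(\E|z|^4)^{1/4}.
\]
Then $a=\re z$, $|z|+\rho\lesssim\eps$ and $Z^2\le M$. We shall prove that $M\lesssim Z^2$ and then that $Z^4\lesssim\eps^{1/4}M^2$.

\subsection{Nonlinear estimates}
Since $|w|,|Hw|\le|P|$, we only need bounds on $P$. By \eqref{eq:GN},
\begin{equation}\label{eq:P}
\|P\|_4^2\lesssim\eps\rho,\qquad\|P\|_6^3\lesssim\eps\rho^2,\qquad\|P\|_8^2\lesssim\eps^{1/2}\rho^{3/2},\qquad\|v\|_4\lesssim\rho^{1/2}.
\end{equation}

\begin{lemma}\label{lem:nonlinear}
Let $h_0=\cD(\varphi^3)\in\cR$. Then
\begin{gather}
\|N(v)+a^2\varphi^3\|_2\lesssim\eps^{1/2}\rho,\qquad\text{so that}\qquad\|N(v)\|_2\lesssim\rho,\label{eq:N}\\
\bigl|B(v)+\tfrac12\sigma^2-a^2\ip v{h_0}\bigr|\lesssim\eps^{1/2}\rho^2 .\label{eq:B}
\end{gather}
\end{lemma}

\begin{proof}
We have $N(x,v)=2\varphi(\cos v-1)+(\sin v-v)\cos K=-\varphi v^2+N_3(x,v)$, where
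\[
|N_3|+|x\partial_xN_3|\lesssim|v|^3,\qquad|\partial_vN_3|\lesssim v^2 .
\]
For $\tau\in\R$ put $\widetilde N(x,\tau)=N(x,a\varphi+\tau)+a^2\varphi^3$. Since $|x\varphi'|\le|\varphi|$,
\begin{equation}\label{eq:Ntilde}
|\widetilde N|+|x\partial_x\widetilde N|\lesssim|a|\varphi^2|\tau|+|\varphi|\tau^2+|a\varphi|^3+|\tau|^3 .
\end{equation}
Thus $\|\widetilde N(w)\|_2\lesssim|a|\|P\|_4+\|P\|_4^2+|a|^3+\|P\|_6^3$. Now \eqref{eq:P} and $|a|\le\rho^{1/2}$ give \eqref{eq:N}.

We prove \eqref{eq:B} with $\sigma+a^2$ in place of $\rho$, for all $v\perp\omega$ with $\|v\|_{H^{1/2}}\lesssim\eps$. By density we may assume that $v$ is regular. Lemma~\ref{lem:linear} gives $\cD v=\cD w=U\cA p$, and therefore
\[
\ip{\cD v}{Lv}=\ip{\cA p}{(\Lambda+1)p}=\tfrac12\sigma^2 .
\]
By the antisymmetry of $\cD$,
\[
\ip{\cD v}{N(v)}=a^2\ip v{h_0}+\ip{\cD w}{\widetilde N(w)} .
\]
Let $\widetilde G(x,\tau)=\int_0^\tau\widetilde N(x,\tau')\,d\tau'$. Lemma~\ref{lem:linear}(iii) and an integration by parts give
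\[
\ip{\cD w}{\widetilde N(w)}=\int\Bigl(\bigl(\tfrac12w+2\varphi Hw\bigr)\widetilde N-\widetilde G-x\partial_x\widetilde G\Bigr)dx ,
\]
with $\widetilde N$, $\widetilde G$ and $\partial_x\widetilde G$ evaluated at $(x,w(x))$. By \eqref{eq:Ntilde} and H\"older's inequality, this integral is bounded by a constant times
\[
|a|\|P\|_8^2+\|P\|_6^3+|a|^3\|P\|_4+\|P\|_4^4\lesssim\eps^{1/2}(\sigma+a^2)^2 .
\]
Together with \eqref{eq:Breg}, this proves \eqref{eq:B}.
\end{proof}

The next lemma controls the velocity $q$ in a weak norm. Let $J=(1-\partial_x^2)^{-1}$ and $Q=\|Jq\|_4$.

\begin{lemma}\label{lem:amplitudes}
We have $\E Q^4\lesssim M^2$. Moreover, for every fixed $h\in\cR$,
\begin{equation}\label{eq:ODE}
|\dot\zeta_h+i\zeta_h|\lesssim\rho,\qquad\E|\zeta_h|^4\lesssim M^2 .
\end{equation}
\end{lemma}

\begin{proof}
The operators $J$ and $JL$ are bounded on $L^4$. The operators $J$ and $J\partial_x$ map $L^2$ into $L^4$. Hence \eqref{eq:system}, \eqref{eq:P} and \eqref{eq:N} give
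\[
\|Jv\|_4+\|Jv_t-Jq\|_4+\|Jq_t\|_4\lesssim\rho^{1/2}.
\]
From $Jq(0)=\int_0^1Jq\,dt-\int_0^1(1-t)Jq_t\,dt$ we obtain
\[
Q(0)\lesssim\rho(0)^{1/2}+\rho(1)^{1/2}+\int_0^1\rho(t)^{1/2}\,dt .
\]
Taking fourth moments and using invariance gives $\E Q^4\lesssim M^2$. Since $|\zeta_h|\lesssim\|v\|_4+Q$, the second estimate in \eqref{eq:ODE} follows.

Finally, by \eqref{eq:system},
\[
\dot\zeta_h+i\zeta_h=c\ip{K'}h-c\ip v{h'}+i\bigl(\ip{N(v)}h-c\ip q{h'}-\ip{(L-1)v}h\bigr).
\]
The last pairing equals $\ip{\Lambda^{1/2}p}{\Lambda^{1/2}U^*h}=O(\sigma)$. All the other terms are $O(\rho)$.
\end{proof}

\subsection{The radiation is controlled by the internal mode}

\begin{proposition}\label{prop:MZ}
If $\eps$ is small enough, then $M\lesssim Z^2$.
\end{proposition}

\begin{proof}
For small $\eps$, \eqref{eq:virial} and \eqref{eq:B} give
\begin{equation}\label{eq:main-ineq}
\E(c^2+\sigma^2)\lesssim\bigl|\E\,a^2\ip v{h_0}\bigr|+\E|c\ip{Sv}q|+\eps^{1/2}M^2 .
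\end{equation}

\emph{Step 1: the first term.} Put $\zeta=\zeta_{h_0}$. The product $a^2\ip v{h_0}=(\re z)^2\re\zeta$ is a linear combination of monomials $\mathfrak m$ with two factors from $\{z,\bar z\}$ and one from $\{\zeta,\bar\zeta\}$. By \eqref{eq:ODE}, each of them satisfies
\[
|\dot{\mathfrak m}+ik\mathfrak m|\lesssim\rho\,(|z|^2+|z||\zeta|)
\]
for some $k\in\{\pm1,\pm3\}$. Since $k\neq0$, \eqref{eq:stat} and H\"older's inequality yield
\[
\bigl|\E\,a^2\ip v{h_0}\bigr|\lesssim M(Z^2+ZM^{1/2})\lesssim M^{3/2}Z .
\]

\emph{Step 2: the second term.} Write $v=a\varphi+UJp+U(1-J)p$. Since $S\varphi\in\cR$, we have $|\ip{S\varphi}q|\lesssim Q$.

The function $SUJp$ is a sum of terms $\varphi'f$ and $H(\varphi'f)$, where $f$ is the real or imaginary part of $\beta JP$. We have $\|f\|_{W^{2,4}}\lesssim\|P\|_4$ and $\varphi'\in H^2(\R)$. Therefore
\[
\|(1-\partial_x^2)SUJp\|_{4/3}\lesssim\|P\|_4,\qquad\text{and so}\qquad|\ip{SUJp}q|\lesssim(\eps\rho)^{1/2}Q .
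\]
Lastly, $\|(1-J)p\|_2\le\sigma$ and $S$ is bounded on $L^2$. Altogether,
\[
|c\ip{Sv}q|\lesssim\rho\bigl(|z|Q+(\eps\rho)^{1/2}Q+\eps\rho\bigr).
\]
By Lemma~\ref{lem:amplitudes} and H\"older's inequality, the mean of the right-hand side is $O(M^{3/2}Z+\eps^{1/2}M^2)$.

\emph{Step 3: conclusion.} We have $M^2\lesssim\E(c^2+\sigma^2)+Z^4$ and $Z^4\le M^{3/2}Z$. Hence \eqref{eq:main-ineq} gives $M^2\lesssim M^{3/2}Z+\eps^{1/2}M^2$. For small $\eps$ the last term can be absorbed.
\end{proof}

\subsection{The Fermi golden rule}
The mode $\varphi$ oscillates with frequency $1$. Through the quadratic term $-a^2\varphi^3$ it drives the frequency $2$. The corresponding odd generalized eigenfunction of $L$, for the spectral value $4$, is $\sin(3x+K)$.

\begin{lemma}\label{lem:gamma}
We have $\displaystyle\gamma:=\int_\R\varphi^3\sin(3x+K)\,dx=-\frac{\pi}{4e^3}$.
\end{lemma}

\begin{proof}
The integral is the imaginary part of
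\[
\int_\R\varphi^3\beta e^{3ix}\,dx=-\int_\R\frac{f(x)}{(x-i)^2}\,dx,\qquad f(x)=\frac{x^3e^{3ix}}{(x+i)^4}.
\]
Here $f(i)=-ie^{-3}/16$ and $f'(i)/f(i)=3/i+3i-4/(2i)=2i$, so $f'(i)=e^{-3}/8$. Closing the contour in the upper half-plane gives $-2\pi if'(i)=-i\pi e^{-3}/4$.
\end{proof}

\begin{proposition}\label{prop:FGR}
If $\eps$ is small enough, then $Z^4\lesssim\eps^{1/4}M^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: a wave packet.} Let $\theta$ be a real even Schwartz function with $\theta(0)=1$ and Fourier support in $[-1,1]$. Set
\[
A=\eps^{-1/2},\qquad p_A=\theta(x/A)\sin3x,\qquad g=Up_A=\theta(x/A)\sin(3x+K).
\]
The formula for $g$ holds because $p_A+iHp_A=-i\theta(x/A)e^{3ix}$. We have $g\perp\varphi,\omega$ and $\|g\|_{H^1}\lesssim A^{1/2}$. The Fourier transform of $p_A$ is supported where $\bigl||\xi|-3\bigr|\le1/A$. Consequently
\[
|\ip vg|=|\ip p{p_A}|\lesssim A^{1/2}\sigma,\qquad
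|\ip v{(L-4)g}|=|\ip p{(\Lambda-3)p_A}|\lesssim A^{-1/2}\sigma .
\]
By dominated convergence, $\gamma_A:=\ip{\varphi^3}g\to\gamma$ as $\eps\to0$.

Put $f=\ip vg$ and $\ell=\ip qg$. Note that $A^{-1/2}=\eps^{1/2}A^{1/2}=\eps^{1/4}$. Then \eqref{eq:system} and \eqref{eq:N} give
\begin{equation}\label{eq:osc}
\dot f=\ell+O(\eps^{1/4}\rho),\qquad\dot\ell=-4f-\gamma_Aa^2+O(\eps^{1/4}\rho).
\end{equation}
Applying \eqref{eq:stat} to $f\ell$, we get $\E\ell^2\lesssim\E(f^2+\rho^2)\lesssim AM^2$. Thus $Y=2f+i\ell$ satisfies
\[
\E|Y|^2\lesssim AM^2,\qquad\dot Y=-2iY-i\gamma_Aa^2+O(\eps^{1/4}\rho).
\]

\emph{Step 2: the resonant term.} By \eqref{eq:ODE}, $\dot z=-iz+O(\rho)$. Hence
\[
\tfrac d{dt}(Y\bar z^2)=-i\gamma_Aa^2\bar z^2+O\bigl(\eps^{1/4}\rho|z|^2+|Y||z|\rho\bigr).
\]
We take the mean and use $|z|^2\le\rho$ and $|z|\lesssim\eps$. Since $|\gamma_A|\ge|\gamma|/2>0$ for small $\eps$,
\[
|\E\,a^2\bar z^2|\lesssim(\eps^{1/4}+\eps A^{1/2})M^2\lesssim\eps^{1/4}M^2 .
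\]
On the other hand, $4a^2\bar z^2=|z|^4+2z\bar z^3+\bar z^4$. The last two monomials have nonzero frequency. As in Step~1 of Proposition~\ref{prop:MZ}, their means are $O(\E|z|^3\rho)=O(\eps M^2)$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The case of $\X^\pm$ was treated after Lemma~\ref{lem:poho}. On $\X^0$, Propositions~\ref{prop:MZ} and~\ref{prop:FGR} give $M^2\lesssim Z^4\lesssim\eps^{1/4}M^2$. Since $M$ is finite, it vanishes when $\eps$ is small. Thus $\sigma=a=c=0$ almost surely. A function $p\in L^2$ with $\Lambda^{1/2}p=0$ is zero, so $v=0$.

By invariance, almost surely $v=0$ and $c=0$ at all rational times. By continuity this holds at all times. Hence $u\equiv K_y$ with $y$ constant.
\end{proof}

\section{The cubic layer: tail and internal modes}\label{sec:cubic}

For $s\in(0,1)$ the layer $\Phi_s$ is odd and increasing, has limits $\pm1$, and solves $\fl\Phi_s=\Phi_s-\Phi_s^3$; see \cite{CS}. The kernel of $\fl$ is $c_s|x-x'|^{-1-2s}$, where
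\[
c_s=\frac{4^ss\,\Gamma(s+\frac12)}{\sqrt\pi\,\Gamma(1-s)} .
\]
We write $[w]^2=\ip{\fl w}w$.

Herbst's inequality \cite{Herbst} in $\R^3$, applied to the radial function $w(|x|)/|x|$, gives for odd $w\in H^s(\R)$
\begin{equation}\label{eq:Hardy}
[w]^2\ge C_s\int_\R\frac{w^2}{|x|^{2s}}\,dx,\qquad C_s=4^s\,\frac{\Gamma(\frac34+\frac s2)^2}{\Gamma(\frac34-\frac s2)^2}.
\end{equation}
The constant in Herbst's inequality is optimal among radial functions. Hence $C_s$ is optimal in \eqref{eq:Hardy}, already among odd functions in $C_c^\infty(\R\setminus\{0\})$. By \eqref{eq:R}, $R(s)C_s=3c_s/s$.

Sharp tail asymptotics for $\Phi_s$ appear in \cite{SK}. We include a short proof of the version we use.

\begin{lemma}\label{lem:tail}
We have $|x|^{2s}\,3(1-\Phi_s(x)^2)\to R(s)C_s$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
For $x>0$ we have $\fl\sgn(x)=(c_s/s)x^{-2s}$. Let $0\le\psi\in C_c^\infty(0,\infty)$, and put $g_\lambda(x)=\lambda^{2s}(1-\Phi_s(\lambda x)^2)$. The layer equation and dominated convergence give, as $\lambda\to\infty$,
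\[
\int\Phi_s(\lambda x)g_\lambda\psi\,dx=\int\Phi_s(\lambda x)\fl\psi\,dx\longrightarrow\frac{c_s}s\int x^{-2s}\psi\,dx .
\]
Since $\Phi_s(\lambda x)\to1$ uniformly on the support of $\psi$, the integral $\int g_\lambda\psi$ has the same limit. Each $g_\lambda$ is decreasing on $(0,\infty)$. Choosing $\psi$ concentrated just to the left of $1$, and then just to the right, we obtain $g_\lambda(1)\to c_s/s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
By Weyl's theorem, the essential spectrum of $\mathcal L_s$ on odd functions is $[2,\infty)$. The number of eigenvalues below $2$ is therefore the maximal dimension of a space of odd functions on which
\[
\mathfrak q(w)=[w]^2-3\int(1-\Phi_s^2)w^2\,dx
\]
is negative definite.

\emph{Step 1: $R(s)>1$.} By the optimality of $C_s$, there is an odd $\psi\in C_c^\infty(\R\setminus\{0\})$ with
\[
\kappa:=R(s)C_s\int|x|^{-2s}\psi^2\,dx-[\psi]^2>0 .
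\]
Let $\psi_\lambda=\lambda^{s-1/2}\psi(\cdot/\lambda)$, so that $[\psi_\lambda]=[\psi]$. By Lemma~\ref{lem:tail}, $\mathfrak q(\psi_\lambda)\to-\kappa$ as $\lambda\to\infty$. When $\lambda'/\lambda$ is large, the supports of $\psi_\lambda$ and $\psi_{\lambda'}$ are disjoint. Moreover $|\fl\psi(x)|\lesssim|x|^{-1-2s}$ gives
\[
|\ip{\fl\psi_\lambda}{\psi_{\lambda'}}|\lesssim(\lambda/\lambda')^{s+1/2}.
\]
Hence, for each $k$, the matrix of $\mathfrak q$ on $\psi_\lambda,\psi_{\lambda^2},\dots,\psi_{\lambda^k}$ tends to $-\kappa$ times the identity as $\lambda\to\infty$. There are thus infinitely many eigenvalues below $2$.

\emph{Step 2: $R(s)<1$.} Fix $\vartheta\in(R(s),1)$. By Lemma~\ref{lem:tail} and \eqref{eq:Hardy}, there is a bounded interval $I$ such that
\[
\mathfrak q(w)\ge(1-\vartheta)[w]^2-3\int_Iw^2\,dx
\]
for odd $w$. By \eqref{eq:Hardy}, the seminorm $[w]$ controls $\|w\|_{H^s(I)}$. So the restriction map to $L^2(I)$ is compact for the norm $[\,\cdot\,]$. It follows that $\mathfrak q\ge0$ on a subspace of finite codimension, and there are finitely many eigenvalues below $2$.

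\emph{Step 3: the threshold.} Let $\digamma=\Gamma'/\Gamma$ and $d(t)=\digamma(\frac34+t)+\digamma(\frac34-t)$. Since $\digamma$ is strictly concave, $d$ is even and strictly decreasing in $|t|$. From \eqref{eq:R},
\[
(\log R)'(s)=d(s-\tfrac14)-d(\tfrac s2).
\]
Thus $R$ decreases on $(0,\frac16)$, increases on $(\frac16,\frac12)$, and decreases strictly on $(\frac12,1)$. Since $\Gamma$ is decreasing on $(0,1)$,
\[
R(\tfrac16)=\frac3{\sqrt\pi}\Bigl(\frac{\Gamma(2/3)}{\Gamma(5/6)}\Bigr)^3>1 .
\]
Also $R(\frac12)=3$, and $R(s)\to0$ as $s\to1$. Hence $R=1$ at exactly one point $s_*$, which lies in $(\frac12,1)$. We have $R>1$ on $(0,s_*)$ and $R<1$ on $(s_*,1)$.
\end{proof}

\end{document}
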